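\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\newtheorem{rmks}[thm]{Remarks}
\newtheorem{ques}[thm]{Question}
\newtheorem{ex}[thm]{Example}

\newcommand{\cO}{\mathcal O}
\newcommand{\cA}{\mathcal A}
\newcommand{\cB}{\mathcal B}
\newcommand{\cC}{\mathcal C}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cF}{\mathcal F}
\newcommand{\cG}{\mathcal G}
\newcommand{\cH}{\mathcal H}
\newcommand{\cI}{\mathcal I}
\newcommand{\cL}{\mathcal L}
\newcommand{\cM}{\mathcal M}
\newcommand{\cN}{\mathcal N}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\cW}{\mathcal W}
\newcommand{\PP}{\mathbb P}
\newcommand{\fm}{\mathfrak m}
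\newcommand{\fp}{\mathfrak p}
\newcommand{\bz}{\mathbf z}
\newcommand{\gf}[2]{\genfrac{[}{]}{0pt}{}{#1}{#2}}
\newcommand{\sExt}{\mathcal{E}xt}
\newcommand{\sHom}{\mathcal{H}om}
\DeclareMathOperator{\Ann}{Ann}
\DeclareMathOperator{\cyc}{cyc}
\DeclareMathOperator{\length}{length}
\DeclareMathOperator{\CH}{CH}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}

\title{Thickening surfaces on fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ferrand showed that every local complete intersection curve in $\PP^3$ has a double structure which is the zero scheme of a section of a rank two vector bundle. For surfaces his construction meets a Chern class obstruction. We overcome it in every positive characteristic $p$: each local complete intersection surface on a smooth projective fourfold has a structure of multiplicity $p^2(p^2-1)$ which is the zero scheme of a section of a rank two bundle. As an application, every codimension two cycle class on such a fourfold has a positive multiple which is the second Chern class of a rank two bundle with trivial determinant.
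\end{abstract}

\maketitle

\section{Introduction}

Rank two vector bundles on a smooth projective variety $X$ are tied to codimension two subschemes by the Serre correspondence \cite{H2,OSS}. The zero scheme $Z$ of a regular section is a local complete intersection (lci for short), and it is \emph{subcanonical}, meaning that $\omega_Z$ extends to a line bundle on $X$. Conversely such a scheme comes from a bundle when a certain $H^2$ vanishes. Few subschemes are subcanonical, but Ferrand \cite{F} found that for curves this condition costs nothing if nilpotents are allowed; see also \cite{BF,H2}.

\begin{thm}[Ferrand]\label{ferrand}
Every lci curve in $\PP^3$ has a double structure which is the zero scheme of a section of a rank two vector bundle.
\end{thm}

The proof works on any smooth projective threefold, so rank two bundles on threefolds are as plentiful as curves. On fourfolds the known bundles come from special constructions. In characteristic zero, the known indecomposable rank two bundles on $\PP^4$ all derive from the bundle of Horrocks and Mumford \cite{HM}. In positive characteristic there are also the bundles of Tango \cite{T}, of Mohan Kumar \cite{MK} and of Mohan Kumar, Peterson and Rao \cite{MKPR}, and those of Ran and Rathmann on $\PP^2\times\PP^2$ \cite{RR}. A bundle on $\PP^4$ can be pulled back to any projective fourfold, but its Chern classes then lie in the ring generated by divisors, and one has no control over which surfaces occur as zero sets. An arbitrary smooth surface leads only to a rank two reflexive sheaf with a curve of singularities. Nollet and Rao \cite{NR} developed smoothing theorems for such sheaves in their study of the linkage classes of the Horrocks--Mumford surface.

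Ferrand's double structure on $S$ is defined by a surjection from the conormal bundle onto a twist of $\omega_S$. When $S$ is a surface, a general such map vanishes at finitely many points, and the double structure is not Cohen--Macaulay there. We show that in positive characteristic a thicker structure can be repaired at all of these points at once.

\begin{thm}\label{main1}
Let $X$ be a smooth projective fourfold over an algebraically closed field of characteristic $p>0$, let $S\subset X$ be an lci surface, and let $\cL$ be a line bundle. For each $a\gg0$ there is an indecomposable rank two vector bundle $\cE$ on $X$ with $\det\cE\cong\cL(-a)$ and a section whose zero scheme $Z$ has the same support as $S$ and has fundamental cycle
\[
[Z]=p^2(p^2-1)\,[S].
\]
\end{thm}

Here $S$ may be reducible or non-reduced. Thus a closed subset of pure dimension two is the zero set of a section of a rank two bundle if and only if it supports an lci scheme. For $p=2$ the multiplicity is $12$, which is the least possible in a statement of this form (Remarks \ref{sharp}).

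The second result says that, up to scaling, there is no restriction on the Chern classes of rank two bundles.

\begin{thm}\label{main2}
Let $X$ be as in Theorem \ref{main1} and put $n=p^2(p^2-1)$.
\begin{enumerate}
\item[(a)] For each $\gamma\in\CH^2(X)$ and all $j\gg0$ there is a rank two bundle on $X$ with trivial determinant and $c_2=n^j\gamma$.
\item[(b)] For each $(\gamma_1,\gamma_2)\in\CH^1(X)\times\CH^2(X)$ and all $j\gg0$ there is a rank two bundle on $X$ with $c_1=n^j\gamma_1$ and $c_2=n^{2j}\gamma_2$.
\end{enumerate}
\end{thm}

We define $Z$ as the annihilator of a twisted section $\lambda$ of the local cohomology sheaf $\cH^2_S(\cO_X)$. In local equations $x,y$ for $S$,
\begin{equation}\label{intro}
\lambda=\frac{\ell}{x^{p^2}y^{p^2}}+\frac{t}{x^{p^2+p}\,y^{p^2-p}},\qquad \ell\in(x,y).
\end{equation}
The first term is a Frobenius version of Ferrand's construction, and it degenerates at finitely many points. The second depends on the choice of $x,y$, and it degenerates along a curve. They have the same multiplicity, and the main point is that their sum has this multiplicity too. It follows that the sum can degenerate only where both terms do, and we can arrange that this happens nowhere. Using Frobenius to build rank two bundles in dimension four goes back to \cite{T,MK,MKPR}, which is the closest earlier work and which suggested looking for a formula like \eqref{intro}. Using it to produce complete intersection thickenings goes back at least to Cowsik and Nori \cite{CN}.

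\subsection{Applications to smoothing and linkage}
Kleiman \cite{K} proved that $\CH^2$ of a smooth projective fourfold is generated by smooth surfaces. After multiplying by a fixed integer, we can take the surfaces to be subcanonical.

\begin{cor}\label{main3}
Let $X$ and $n$ be as in Theorem \ref{main2}.
\begin{enumerate}
\item[(a)] For each $\gamma\in\CH^2(X)$ there is a smooth connected subcanonical surface $Y\subset X$ with $[Y]\equiv n\gamma$ modulo products of divisor classes.
\item[(b)] Every lci surface in $\PP^4$ has an lci thickening which is evenly linked to a smooth connected subcanonical surface that is not a complete intersection.
\end{enumerate}
\end{cor}

Nollet and Rao \cite{NR} exploit the fact that the bundle attached to the even linkage class of the Horrocks--Mumford surface has a rank two locally free quotient by a sum of line bundles. The proof of (b) shows that in positive characteristic every smooth surface in $\PP^4$ supports a member of a class with this property.

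Our method gives nothing in characteristic zero. There Theorem \ref{main1}, even for a plane in $\PP^4$, would contradict the expectation of Grauert and Schneider \cite{GS} that unstable rank two bundles on $\PP^4$ split. In higher dimension we obtain a bundle outside a set of codimension five (Theorem \ref{general}), which leaves the following open.

\begin{ques}
In positive characteristic, is every smooth threefold in a smooth projective fivefold the zero set of a section of a rank two bundle?
\end{ques}

Section 2 contains the local algebra behind \eqref{intro}. In Section 3 we globalize it and prove Theorem \ref{main1}. Theorem \ref{main2} and Corollary \ref{main3} are deduced in Section 4.

Throughout, the ground field is algebraically closed of characteristic $p>0$ and $\cO(1)$ is a very ample line bundle. We fix a power $q>1$ of $p$ and set
\[
Q=q^2,\qquad n=Q(Q-1)=(Q+q)(Q-q).
\]
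The statements above are the case $q=p$.

\section{Local cohomology classes and complete intersections}

We describe complete intersection thickenings by classes in local cohomology. The computation that drives the paper is Proposition \ref{absorb}, and Lemma \ref{stable} is the criterion that carries it across the locus where the second term of \eqref{intro} degenerates.

Let $(R,\fm)$ be a regular local ring of characteristic $p$, let $I\subset\fm$ be generated by a regular sequence of length two, and put $H=H^2_I(R)$. Call $f,g\in R$ a \emph{parameter pair} if $\sqrt{(f,g)}=\sqrt I$. Such a pair is a regular sequence and gives an identification $H=R_{fg}/(R_f+R_g)$. We write $\gf{r}{f,\,g}$ for the class of $r/fg$. Two standard facts will be used; see \cite[\S7]{L} for the calculus of these symbols. First, $r\mapsto\gf{r}{f,\,g}$ induces an isomorphism
\begin{equation}\label{socle}
R/(f,g)\ \cong\ (0:_H(f,g)).
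\end{equation}
Second, if two parameter pairs are related by $(f',g')^T=M(f,g)^T$ for a matrix $M$ over $R$, then
\begin{equation}\label{trans}
\gf{r}{f,\ g}=\gf{r\det M}{f',\ g'}.
\end{equation}
By \eqref{socle}, an element of $H$ which vanishes at every minimal prime of $I$ is zero.

\begin{defn}\label{regular}
A class $\lambda\in H$ is \emph{regular} if $\lambda=\gf{u}{f,\,g}$ for some parameter pair $f,g$ and some unit $u$. The \emph{cycle} of any $\lambda\in H$ is
\[
\cyc\lambda=[R/\Ann\lambda]=\sum_{\fp}\length(R_\fp\lambda)\,[R/\fp],
\]
where $\fp$ runs over the minimal primes of $I$.
\end{defn}

A regular class $\gf{u}{f,\,g}$ has annihilator $(f,g)$ and generates $(0:_H(f,g))$. Cycles are computed with the rule $[R/(f_1f_2,g)]=[R/(f_1,g)]+[R/(f_2,g)]$.

\begin{lem}\label{first}
Let $I=(x,y)$ and $\ell\in I\setminus\fm I$. Then $\gf{\ell}{x^Q,\,y^Q}$ is regular, with cycle $n[R/I]$.
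\end{lem}

\begin{proof}
Choose $z$ so that $(\ell,z)^T=M(x,y)^T$ with $M$ invertible. Raising to the $Q$th power relates $(\ell^Q,z^Q)$ to $(x^Q,y^Q)$ by a matrix of determinant $(\det M)^Q$. By \eqref{trans},
\[
\gf{\ell}{x^Q,\ y^Q}=\gf{\ell(\det M)^Q}{\ell^Q,\ z^Q}=\gf{(\det M)^Q}{\ell^{Q-1},\ z^Q}.
\]
The last class is regular, with cycle $(Q-1)Q\,[R/I]$.
\end{proof}

Adding a second term removes the hypothesis on $\ell$ and leaves the cycle unchanged.

\begin{prop}\label{absorb}
Let $I=(x,y)$, let $\ell\in I$ be arbitrary, and let $t\in R$ be a unit. Then
\[
\lambda=\gf{\ell}{x^Q,\ y^Q}+\gf{t}{x^{Q+q},\ y^{Q-q}}
\]
is regular, with cycle $n[R/I]$.
\end{prop}

\begin{proof}
Put $\xi=x^q$ and $\eta=y^q$. Write $\ell=ax+by$, so that $\ell^q=a^q\xi+b^q\eta$. Define
\[
w=t\eta+\ell\xi,\qquad g=t\,w^{q-1}-b^q\xi^q.
\]
Bringing the two terms of $\lambda$ to a common denominator gives $\lambda=\gf{w}{\xi^{q+1},\,\eta^q}$. Since $w^q=t^q\eta^q+(a^q\xi+b^q\eta)\xi^q$, we have
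\begin{align*}
wg&=t^{q+1}\eta^q+t(a^q\xi+b^q\eta)\xi^q-b^q\xi^q(t\eta+\ell\xi)\\
&=t^{q+1}\eta^q+(ta^q-b^q\ell)\,\xi^{q+1}.
\end{align*}
Thus $(\xi^{q+1},wg)$ is obtained from $(\xi^{q+1},\eta^q)$ by a triangular matrix whose determinant is the unit $t^{q+1}$. Moreover $g\equiv t^q\eta^{q-1}$ modulo $\xi$, so $\xi^{q+1},g$ is a parameter pair. Two applications of \eqref{trans} give
\[
\lambda=\gf{t^{q+1}w}{\xi^{q+1},\ wg}=\gf{t^{q+1}}{\xi^{q+1},\ g}.
\]
Hence $\lambda$ is regular, and
\[
\cyc\lambda=(q+1)\,[R/(\xi,\eta^{q-1})]=(q+1)(q-1)q^2\,[R/I]=n[R/I].\qedhere
\]
\end{proof}

Where $t$ is not a unit we will have no formula for the second term. The next lemma shows that none is needed. Its proof is a linkage argument in the manner of Peskine and Szpiro \cite{PS}.

\begin{lem}\label{stable}
Let $\lambda_0\in H$ be regular, let $\nu\in H$ be arbitrary, and let $t\in\fm$ lie in no minimal prime of $I$. If $\lambda=\lambda_0+t\nu$ has the same cycle as $\lambda_0$, then $\lambda$ is regular.
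\end{lem}

\begin{proof}
Choose a parameter pair $F,G$ annihilating $\lambda_0$ and $\nu$. The ring $B=R/(F,G)$ is Gorenstein, of dimension $d\geq1$ say. By \eqref{socle} we identify $B$ with $(0:_H(F,G))$ and view $\lambda_0,\nu,\lambda$ as elements of $B$. Extend $t$ to a system of parameters $\bz=(t,z_2,\dots,z_d)$ of $B$, and put
\[
C_0=B/\lambda_0B,\qquad C=B/\lambda B.
\]
As $\lambda\equiv\lambda_0$ modulo $t$, we have $C/\bz C=C_0/\bz C_0$.

We first check that $C_0$ is zero or Cohen--Macaulay of dimension $d$. Let $\Ann\lambda_0=(f,g)$ and $J=(f,g)B$. Regularity of $\lambda_0$ gives $\lambda_0B=(0:_BJ)$. The module $B/J=R/(f,g)$ is maximal Cohen--Macaulay over $B$, hence so is $J$ if it is nonzero. Dualizing $0\to J\to B\to B/J\to0$ into $B$ gives $C_0\cong\Hom_B(J,B)$, which is zero or maximal Cohen--Macaulay.

The same holds for $C$. If $C_0=0$, then $C=0$ by Nakayama's lemma. Otherwise, $C$ and $C_0$ have the same length at each minimal prime of $B$ because $\cyc\lambda=\cyc\lambda_0$. So $\dim C=d$, and the associativity formula for multiplicities \cite[Theorem 14.7]{M} gives
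\[
e(\bz;C)=e(\bz;C_0)=\length(C_0/\bz C_0)=\length(C/\bz C).
\]
A local ring in which the multiplicity of some parameter ideal equals its colength is Cohen--Macaulay \cite[Theorem 17.11]{M}, so $C$ is Cohen--Macaulay.

It follows that $\lambda B\cong R/\Ann\lambda$ is Cohen--Macaulay of dimension $d$, and that $0\to\lambda B\to B\to C\to0$ stays exact modulo $\bz$. The same is true for $\lambda_0$. Since $\lambda$ and $\lambda_0$ have the same image in $B/\bz B$, we obtain
\[
R/(\Ann\lambda,\bz)\ \cong\ \lambda(B/\bz B)\ =\ \lambda_0(B/\bz B)\ \cong\ R/(f,g,\bz).
\]
The ring on the right is Gorenstein, so $R/\Ann\lambda$ is Gorenstein of codimension two. By Serre's theorem \cite[Corollary 21.20]{E}, $\Ann\lambda$ is generated by two elements $f',g'$. They form a parameter pair because every minimal prime of $I$ occurs in $\cyc\lambda$.

Finally, $\lambda B\subset(0:_B(f',g'))=(0:_H(f',g'))$, and both modules are isomorphic to $R/(f',g')$. Their quotient is therefore a submodule of $C$ of dimension less than $d$, and so it is zero. Thus $\lambda$ generates $(0:_H(f',g'))$, and it is regular by \eqref{socle}.
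\end{proof}

\section{Surfaces that are not subcanonical}

We now build a global class with the local shape \eqref{intro} and feed it into the Serre construction. The dimension plays no role until the last step, so we work in general and obtain Theorem \ref{main1} as a case of Theorem \ref{general}.

Let $X$ be a smooth projective variety and let $S\subset X$ be a nonempty lci subscheme of codimension two, with ideal sheaf $\cI$. Put $\cH=\cH^2_S(\cO_X)$. This is a quasi-coherent sheaf whose stalks along $S$ are the modules $H$ of Section 2. Definition \ref{regular} applies to the germs of a section of $\cH\otimes\cA$ for any line bundle $\cA$, since it is unaffected by multiplication by units.

Let $\cI^{[Q]}$ be the ideal generated by the $Q$th powers of local sections of $\cI$, and define coherent subsheaves of $\cH$ by
\[
\cD=(0:_{\cH}\cI^{[Q]}),\qquad \cW=\cI\cdot\cD.
\]
If $x,y$ are any local generators of $\cI$, then $\cI^{[Q]}=(x^Q,y^Q)$ locally. So $\cD$ is an invertible $\cO_X/\cI^{[Q]}$-module, and the local sections of $\cW$ are the classes $\gf{\ell}{x^Q,\,y^Q}$ with $\ell\in\cI$. Since $\cI^{[Q]}\subset\cI^2$, the quotient $\cW/\cI\cW\cong(\cI/\cI^2)\otimes\cD$ is a rank two vector bundle on $S$.

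The first term of \eqref{intro} will be a twisted section of $\cW$. The second comes from the following data.

\begin{defn}\label{corrector}
Let $\cM$ be a line bundle. A \emph{corrector with twist $\cM$} consists of a line bundle $\cM'$ and sections
\[
h\in H^0(\cM'),\qquad \nu\in H^0(\cH\otimes\cM\otimes\cM'^{-1})
\]
with two properties.
\begin{enumerate}
\item[(a)] The section $h$ is nonzero at each generic point of $S$.
\item[(b)] At each $P\in S$ with $h(P)\neq0$ there are generators $x,y$ of $\cI_P$ and a unit $u$ such that $\nu_P=\gf{u}{x^{Q+q},\,y^{Q-q}}$ in a local trivialization.
\end{enumerate}
\end{defn}

\begin{lem}\label{exists}
There is a corrector with twist $\cO(m)$ for some $m$.
\end{lem}

\begin{proof}
In the semilocal ring of $X$ at the generic points of $S$, the ideal $\cI$ is generated by two elements $x,y$. They generate $\cI$ on an open set $U$ containing those points. Choose $e>0$ and $h\in H^0(\cO(e))$ vanishing on $X\setminus U$ but at no generic point of $S$. The class $\gf{1}{x^{Q+q},\,y^{Q-q}}$ is a section of $\cH$ over $X_h\subset U$. Since $\cH$ is quasi-coherent, its product with some power $h^i$ extends to a section $\nu$ of $\cH(ie)$ \cite[II, Lemma 5.14]{H1}. Take $\cM'=\cO(e)$ and $m=(i+1)e$.
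\end{proof}

\begin{prop}\label{glue}
Assume that there is a corrector with twist $\cM$. Let $\cA$ be a line bundle such that $\cW\otimes\cA$ and $\cA\otimes\cM^{-1}$ are globally generated and $H^2(X,\cA)=0$. Then there are a subscheme $Z$ with the same support as $S$ and with $[Z]=n[S]$, a closed set $\Sigma\subset S$ of codimension at least five in $X$, and an exact sequence
\begin{equation}\label{serre}
0\to\cO_X\to\cE\to\cI_Z\otimes\cA^{-1}\to0
\end{equation}
in which $\cE$ is locally free on $X\setminus\Sigma$.
\end{prop}

\begin{proof}
Let $(h,\nu)$ be the corrector and let $d=\dim S$. Take a general section $\lambda_0\in H^0(\cW\otimes\cA)$, and let $V\subset S$ be the zero set of its image in the rank two bundle $(\cW/\cI\cW)\otimes\cA$. This bundle is generated by $H^0(\cW\otimes\cA)$, so vanishing at a given point imposes two linear conditions on $\lambda_0$. Counting dimensions over $S$ and over $S\cap\{h=0\}$ gives
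\[
\dim V\leq d-2,\qquad \dim(V\cap\{h=0\})\leq d-3,
\]
where a set of negative dimension is empty. Next choose $h'\in H^0(\cA\otimes\cM^{-1})$ which is nonzero at every generic point of $S$ and of $V$. Put
\[
t=hh',\qquad \Sigma=V\cap\{t=0\},\qquad \lambda=\lambda_0+t\nu\in H^0(\cH\otimes\cA).
\]
Then $\dim\Sigma\leq d-3$.

We claim that $\lambda$ is regular at each point $P\in S\setminus\Sigma$. Suppose first that $t(P)\neq0$. In the generators $x,y$ of Definition \ref{corrector}(b), the germ $\lambda_P$ has the form treated in Proposition \ref{absorb}, so it is regular. This case includes the generic points of $S$, and it shows that $\cyc\lambda=n[S]$. Now suppose that $t(P)=0$, so that $P\notin V$. By Lemma \ref{first}, $\lambda_0$ is regular at $P$ and has the same cycle there as $\lambda$. As $t$ is nonzero at the generic points of $S$, Lemma \ref{stable} applies and proves the claim.

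Let $\cI_Z$ be the kernel of $\lambda:\cO_X\to\cH\otimes\cA$. Then $Z$ has the same support as $S$ and $[Z]=n[S]$. Because $\cH^i_S(\cO_X)=0$ for $i<2$, there are canonical isomorphisms
\[
\sExt^1(\cI_Z,\cA)\cong\sExt^2(\cO_Z,\cA)\cong\sHom(\cO_Z,\cH\otimes\cA).
\]
So $\lambda$ is a global section of $\sExt^1(\cI_Z,\cA)$. By the claim, away from $\Sigma$ the scheme $Z$ is lci and $\lambda$ generates this sheaf. The local-to-global spectral sequence gives an exact sequence
\[
\Ext^1(\cI_Z,\cA)\to H^0(\sExt^1(\cI_Z,\cA))\to H^2(X,\cA)=0,
\]
so $\lambda$ lifts to an extension \eqref{serre}. An extension of a codimension two complete intersection ideal by the local ring is free when its class generates $\Ext^1$ (Serre's lemma, \cite[I, \S5.1]{OSS}). Hence $\cE$ is locally free off $\Sigma$.
\end{proof}

\begin{thm}\label{general}
Let $X$ be a smooth projective variety of any dimension, $S\subset X$ an lci subscheme of codimension two, and $\cL$ a line bundle. For each $a\gg0$ there are a closed set $\Sigma\subset S$ of codimension at least five in $X$ and a rank two bundle on $X\setminus\Sigma$ with determinant $\cL(-a)$, having a section whose zero scheme is supported on $S\setminus\Sigma$ and has cycle $n[S\setminus\Sigma]$.
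\end{thm}

\begin{proof}
Fix a corrector by Lemma \ref{exists}. By Serre's theorems, $\cA=\cL^{-1}(a)$ satisfies the hypotheses of Proposition \ref{glue} for all $a\gg0$. The section is the first map in \eqref{serre}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
When $\dim X=4$ the set $\Sigma$ in Theorem \ref{general} is empty, so only indecomposability remains. If $\cE$ were a sum of two line bundles, both components of the section would be nonzero, because $Z$ is nonempty of codimension two. Their product would be a nonzero section of $\cL(-a)$, which is impossible for $a\gg0$.
\end{proof}

\begin{rmks}\label{sharp}
(a) By Riemann--Roch, the Chern classes of a rank two bundle on $\PP^4$ satisfy Schwarzenberger's congruence
\[
c_2(c_2+1-3c_1-2c_1^2)\equiv0\pmod{12};
\]
see \cite[I, \S6.1]{OSS}. Suppose that Theorem \ref{main1} holds for a plane in $\PP^4$ with a multiplicity $\mu$ in place of $p^2(p^2-1)$. Taking $c_1\equiv0$ and $c_1\equiv1$ modulo $12$ and subtracting gives $5\mu\equiv0$, so $12$ divides $\mu$. The multiplicity is therefore optimal when $p=2$.

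(b) The scheme $Z$ contains $S$. At the generic points its ideal is $(\xi^{q+1},g)\subset I$, in the notation of Proposition \ref{absorb}, and $S$ has no embedded points.
\end{rmks}

\begin{ex}\label{plane}
Let $S\subset\PP^4$ be the plane $x=y=0$. Choose forms $a,b,t$ of degrees $e,e,e+1$ with no common zero on $S$, where $e\geq1$. Then
\[
\lambda=\gf{ax+by}{x^Q,\ y^Q}+\gf{t}{x^{Q+q},\ y^{Q-q}}
\]
is a section of $\cH(e+1-2Q)$. The proof of Proposition \ref{glue} shows that it is regular everywhere, so it defines a rank two bundle with $c_1=2Q-e-1$ and $c_2=Q(Q-1)$. For $q=2$ and $e=1$ we get $c_1=6$ and $c_2=12$, the Chern classes of Tango's bundle \cite{T} restricted to a hyperplane.
\end{ex}

\begin{ex}\label{veronese}
Let $S\cong\PP^2$ be the Veronese surface in $\PP^4$. Its normal bundle $\cN_S$ has $c_1=7$ and $c_2=16$, and $\omega_S\otimes\cO_{\PP^4}(i)=\cO_{\PP^2}(2i-3)$. Hence
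\[
c_2\bigl(\cN_S\otimes\omega_S\otimes\cO_{\PP^4}(i)\bigr)=16+7(2i-3)+(2i-3)^2=4i^2+2i+4.
\]
This is never zero, so Ferrand's construction fails for every twist. Theorem \ref{main1} nevertheless realizes $S$ as the zero set of a section of a rank two bundle with $c_2=4p^2(p^2-1)$.
\end{ex}

\section{Applications to Chern classes and linkage}

In this section $X$ is a smooth projective fourfold, and $\Pi\subset\CH^2(X)$ is the subgroup generated by products of two divisor classes. Theorem \ref{main1} immediately realizes $n\gamma$ as a second Chern class modulo $\Pi$. To prove Theorem \ref{main2} we remove the error in $\Pi$ by applying Proposition \ref{glue} repeatedly, each time to a zero scheme of the bundle just constructed.

We use two results which hold in every characteristic. The first is Kleiman's theorem \cite{K}: if $\cG$ is a bundle of rank $r\geq2$ on $X$ and $\cG(-1)$ is globally generated, then $r-1$ general sections of $\cG$ become dependent along a smooth surface of class $c_2(\cG)$. This surface is nonempty because $c_2(\cG)$ has positive degree. The second is Fujita's vanishing theorem \cite{Fuj}: for a coherent sheaf $\cF$ there is an $m$ such that $\cF(m)\otimes\cN$ has no higher cohomology for any nef line bundle $\cN$. By Castelnuovo--Mumford regularity, all the sheaves $\cF(m+4)\otimes\cN$ are then globally generated.

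The following lemma is Kleiman's argument for smoothing cycles.

\begin{lem}\label{cycles}
Each $\gamma\in\CH^2(X)$ is congruent modulo $\Pi$ to the class of a smooth surface.
\end{lem}

\begin{proof}
An integral surface $V\subset X$ has $c_1(\cO_V)=0$ and $c_2(\cO_V)=-[V]$ \cite[Example 15.3.1]{Ful}. Hence $\gamma=c_2([\cG]-[\cG'])$ for some vector bundles $\cG,\cG'$. Write $\cG'$ as a quotient of a sum of line bundles, with kernel $\cG''$. Then $c_2(\cG\oplus\cG'')\equiv\gamma$ modulo $\Pi$. Adding line bundles and twisting do not change $c_2$ modulo $\Pi$, so we may assume that Kleiman's theorem applies to $\cG\oplus\cG''$.
\end{proof}

We write $B,C$ for the first Chern classes of line bundles $\cB,\cC$.

\begin{lem}\label{step}
Let $\cE$ be a rank two bundle with trivial determinant. There is an integer $m$ such that, whenever $\cB(-m)$ and $\cC(-m)$ are nef, there is a rank two bundle with trivial determinant and second Chern class
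\[
n\,(c_2(\cE)+B^2)-C^2.
\]
\end{lem}

\begin{proof}
Fix $e>0$ and $w_1,w_2\in H^0(\cE(e))$ such that $h=w_1\wedge w_2\in H^0(\cO(2e))$ is nonzero. For $m$ large, $\cE\otimes\cB(-1)$ is globally generated. A general section $v$ of $\cE\otimes\cB$ then vanishes along a smooth surface $S$ of class $c_2(\cE)+B^2$ with no component in $\{h=0\}$. We will verify the hypotheses of Proposition \ref{glue} for $S$ and $\cA=\cC^2$, with a bound on $m$ that does not depend on $\cB$, $\cC$ or $v$.

Let $v_1,v_2$ be the components of $v$ in a local frame. By \eqref{trans}, the classes $\gf{1}{v_1^Q,\,v_2^Q}$ glue to a generator of $\cD\otimes\det(\cE\otimes\cB)^{-Q}=\cD\otimes\cB^{-2Q}$. Since $\cI$ is a quotient of $\cE^\vee\otimes\cB^{-1}$, the sheaf $\cW$ is a quotient of $\cE^\vee\otimes\cB^{2Q-1}$.

The sections $x=w_1\wedge v$ and $y=w_2\wedge v$ of $\cB(e)$ generate $\cI$ on $X_h$. They define
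\[
\nu_0=\gf{1}{x^{Q+q},\ y^{Q-q}}\in H^0\bigl(X_h,\ \cH\otimes\cB(e)^{-2Q}\bigr).
\]
Locally on $X$, Cramer's rule gives $hv_i\in(x,y)$, so $(hv_i)^{2Q}\in(x^{Q+q},y^{Q-q})$. By \eqref{trans},
\[
h^{4Q}\nu_0=\gf{r}{v_1^{2Q},\ v_2^{2Q}}
\]
for a regular function $r$. Thus $h^{4Q}\nu_0$ extends locally across $\{h=0\}$. The local extensions glue to a global section $\nu$, because sections of $\cH$ are determined at the generic points of $S$. The pair $(h,\nu)$ is a corrector with twist $\cM=\cB^{-2Q}(6Qe+2e)$.

It is now enough that $\cE^\vee\otimes\cB^{2Q-1}\otimes\cC^2$ and $\cB^{2Q}\otimes\cC^2(-6Qe-2e)$ be globally generated and that $H^2(X,\cC^2)=0$. By Fujita's theorem this holds for $m$ large in terms of $\cE$, $e$ and $Q$. Proposition \ref{glue} gives a bundle $\cE'$ with $\det\cE'=\cC^{-2}$ and $c_2(\cE')=n[S]$. The bundle $\cE'\otimes\cC$ has trivial determinant and $c_2=n[S]-C^2$.
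\end{proof}

\begin{proof}[Proof of Theorem \ref{main2}]
Let $\cR\subset\CH^2(X)$ be the set of second Chern classes of rank two bundles with trivial determinant. We first show that for all ample classes $B$ and $C$,
\begin{equation}\label{pell}
c\in\cR\ \Longrightarrow\ n\,(c+B^2-nC^2)\in\cR.
\end{equation}
When $B$ and $C$ are sufficiently ample, this is Lemma \ref{step} for the pair $(B,nC)$. Since $(2Q-1)^2-4n=1$, the substitution
\[
(B,C)\ \longmapsto\ \bigl((2Q-1)B+2nC,\ \ 2B+(2Q-1)C\bigr)
\]
leaves $B^2-nC^2$ unchanged. Iterating it makes both classes as ample as we wish, which proves \eqref{pell}.

Let $B,B'$ be ample. Applying \eqref{pell} with the pair $(B,B)$ and then with the pair $(nB,B')$ gives
\begin{equation}\label{diff}
c\in\cR\ \Longrightarrow\ n^2\,(c+B^2-B'^2)\in\cR.
\end{equation}
Replacing $B,B'$ by $n^iB,n^iB'$, we see that $n^{2i}c\in\cR$ implies $n^{2i+2}(c+B^2-B'^2)\in\cR$. For any divisor classes $D,D'$ and any sufficiently ample $B$,
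\[
2DD'=\bigl((B+D+D')^2-(B+D)^2\bigr)+\bigl(B^2-(B+D')^2\bigr).
\]
So each element of $2\Pi$ is a finite sum of differences of squares of ample classes. We may also take $B=B'$ in \eqref{diff}, and therefore
\begin{equation}\label{move}
c\in\cR,\ \ \sigma\in2\Pi\ \Longrightarrow\ n^{2i}(c+\sigma)\in\cR\quad\text{for all }i\gg0.
\end{equation}

Now let $\gamma\in\CH^2(X)$, and choose a smooth surface $S$ with $[S]\in\gamma+\Pi$ by Lemma \ref{cycles}. For $a\gg0$, Theorem \ref{main1} gives a bundle $\cE$ with $\det\cE=\cO(-4a)$ and $c_2(\cE)=n[S]$. Then $\cE(2a)$ has trivial determinant, and since $n$ is even,
\[
c_2(\cE(2a))=n[S]-4a^2c_1(\cO(1))^2\ \in\ n\gamma+2\Pi.
\]
By \eqref{move}, $n^{2i+1}\gamma\in\cR$ for all $i\gg0$. The same argument for $n\gamma$ gives the even exponents, and (a) follows.

For (b), put $\gamma=n^2\gamma_2-(n/2)^2\gamma_1^2$. By (a), for $j\gg0$ there is a bundle with trivial determinant and $c_2=n^{2j-2}\gamma$. Twisting it by a line bundle of class $(n^j/2)\gamma_1$ gives the required Chern classes.
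\end{proof}

\begin{rmk}
A twist of a bundle pulled back from a projective space has $c_2\in\Pi$, and so does an extension of line bundles. If no positive multiple of $\gamma$ lies in $\Pi$, the bundles of Theorem \ref{main2}(a) are therefore of neither kind.
\end{rmk}

\begin{proof}[Proof of Corollary \ref{main3}]
Let $S\subset X$ be an lci surface, and take $\cE$ and $Z$ from Theorem \ref{main1} with $\det\cE=\cO(-a)$. For $m\gg0$, a general section of $\cE(m)$ vanishes along a smooth surface $Y$ with
\[
\omega_Y\cong\omega_X(2m-a)|_Y,\qquad [Y]=n[S]+m(m-a)\,c_1(\cO(1))^2.
\]
By Serre duality and Serre vanishing, $H^1(\cE^\vee(-m))=H^2(\cO(a-2m))=0$ for $m\gg0$. The Koszul resolution of $\cI_Y$ then gives $H^1(\cI_Y)=0$, so $Y$ is connected. Together with Lemma \ref{cycles}, this proves (a).

For (b) let $X=\PP^4$. Since $\cE$ is indecomposable, $Y$ is not a complete intersection \cite[I, \S5.2]{OSS}. A set of generators of $H^1_*(\cE^\vee)$ defines an extension
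\[
0\to\cP\to\cN\to\cE\to0
\]
in which $\cP$ is a sum of line bundles and $H^1_*(\cN^\vee)=0$. Composing with the surjections from $\cE$ onto $\cI_Z(-a)$ and $\cI_Y(m-a)$ gives resolutions
\begin{gather*}
0\to\cP\oplus\cO\to\cN\to\cI_Z(-a)\to0,\\
0\to\cP\oplus\cO(-m)\to\cN\to\cI_Y(m-a)\to0.
\end{gather*}
By Rao's theorem \cite{R}, two locally Cohen--Macaulay subschemes of codimension two with resolutions of this form by the same bundle $\cN$ are evenly linked.
\end{proof}

\end{document}
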